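\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Independence of points on superelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a squarefree polynomial of degree $n$, and let $p$ be a prime that is large in terms of $n$ and $k$. We prove that any $k$ algebraic points of $y^p=f(x)$ with distinct nonzero values of $f$ are linearly independent over $\Z[\zeta_p]$ in the Jacobian, provided their heights exceed an explicit constant that does not depend on $f$. It follows that such a curve over $\Q$ of Mordell--Weil rank $r<k$ has at most $n(r+3)+1$ rational points, however large its genus. Over any number field, we show how to determine all points of degree at most $n/2$ once enough points are known to account for the rank.
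\end{abstract}
\maketitle

\section{Introduction}

For a curve over $\Q$ of genus $g$ whose Jacobian has rank $r<g$, Coleman \cite{Col} turned Chabauty's argument into an explicit bound for the number of rational points. Caro and Pasten \cite{CP} obtained a bound of this kind for surfaces in abelian varieties of rank at most one. Balakrishnan and Caro \cite{BC} sharpened it for the surface $W_2$ of a hyperelliptic curve of genus $3$. Together with a criterion of Siksek \cite{Sik}, this allowed them to find all unexpected quadratic points on three curves of rank one.

Such bounds are usually far from the truth, and they are not guaranteed to certify that a list of points is complete. One expects much more: points on a curve should be independent in the Jacobian unless the geometry forces a relation. The rank alone would then bound the number of essentially different points, and $r$ known points would exclude all others. Stoll \cite{Sto} proved a statement of this kind for all but finitely many twists of one fixed curve.

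We prove it for all superelliptic curves of large prime exponent, uniformly in the curve and in the number field. Let $f$ be squarefree of degree $n\ge2$, let $p>2n$ be prime, and let $C$ be the smooth projective model of
\[
y^p=f(x).
\]
It has genus $g=(p-1)(n-1)/2$ and one point $\infty$ at infinity. Let $J$ be its Jacobian. For $\ell\ge1$ put
\[
p_0(\ell)=10^{18}n^{24}\ell^{10},\qquad e_0(\ell)=350\,\ell^2n\log p .
\]

\begin{theorem}\label{ThmQ}
Let $f\in\Q[x]$, let $r$ be the rank of $J(\Q)$, and suppose that $p\ge p_0(r+1)$. Then $f(\Q)$ contains at most $r+2$ nonzero $p$-th powers. In particular,
\[
\#C(\Q)\le n(r+3)+1 .
\]
\end{theorem}

For comparison, the bound of Katz, Rabinoff and Zureick-Brown \cite{KRZB} for $r\le g-3$ is quadratic in $g$. The bound of Yu, Yuan and Zhou \cite{YYZ}, which holds for all curves, has the form $10^{13}g^8c(g)^r$.

Theorem \ref{ThmQ} comes from a statement over $\Qb$. Let $\alpha_1,\dots,\alpha_n$ be the roots of $f\in\Qb[x]$, let $h$ be the absolute logarithmic Weil height, and put $h(f)=\sum_i h(\alpha_i)$. Let $C^\circ$ be the set of affine points of $C(\Qb)$ with $y\neq0$. For $P=(x,y)\in C^\circ$ write $f(P)=f(x)$ and
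\[
e(P)=h\Big(\frac1{x-\alpha_1}:\dots:\frac1{x-\alpha_n}\Big).
\]
We identify $P$ with the class of $(P)-(\infty)$. The action of $G=\mu_p$ on $y$ makes $J(\Qb)\otimes\Q$ a vector space over $\Q(\zeta_p)$.

\begin{theorem}\label{ThmInd}
Suppose that $p\ge p_0(k)$. Let $P_1,\dots,P_k\in C^\circ$ have distinct values $f(P_i)$ and satisfy $e(P_i)\ge e_0(k)$. Then $P_1,\dots,P_k$ are linearly independent over $\Q(\zeta_p)$.
\end{theorem}

The height condition is usually automatic. If $n\ge3$, every $P\in C^\circ$ satisfies
\begin{equation}\label{nosmall}
h\Big(\frac{\alpha_3-\alpha_1}{\alpha_2-\alpha_1}\Big)\le 2e(P)+2\log2,
\end{equation}
because the ratio equals $(1-s_3)/(1-s_2)$ with $s_i=(x-\alpha_i)/(x-\alpha_1)$. So for fixed $n$, $p$, $k$ and a fixed number field, only finitely many $\Qb$-isomorphism classes of curves have a point that violates it.

The third theorem concerns the problem of \cite{BC}. For $f\in K[x]$, call $Q\in C^\circ$ \emph{$f$-primitive} if $K(Q)=K(f(Q))$. Rational points are $f$-primitive, and so are quadratic points with $f(Q)\notin K$.

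\begin{theorem}\label{ThmDeg}
Let $K$ be a number field and $f\in K[x]$. Suppose that $J(K)$ spans a $\Q(\zeta_p)$-space of dimension at most $r$. Let $d\ge1$, put $\ell=(r+1)d^4$, and suppose that $p\ge p_0(\ell)$. Let $T$ be the set of values $f(Q)$, where $Q$ is $f$-primitive of degree at most $d$ over $K$ and $e(Q)\ge e_0(\ell)$.
\begin{itemize}
\item[(i)] The set $T$ consists of at most $r$ Galois orbits over $K$.
\item[(ii)] If it consists of exactly $r$ orbits and $2d\le n$, then every $Q\in C^\circ$ of degree at most $d$ over $K$ satisfies
\[
f(Q)\in T\qquad\text{or}\qquad h(x(Q))\le 14d^2h(f)+2e_0(\ell).
\]
\end{itemize}
\end{theorem}

No constant depends on $K$. If $\zeta_p\in K$, one may take $r=\operatorname{rank}J(K)/(p-1)$, so the theorem allows ranks well above $g$.

The proof shows that two points with different values of $f$ have nearly orthogonal $G$-orbits for the N\'eron--Tate pairing. The inequalities of Mumford \cite{Mum} and Vojta \cite{Voj91} go in this direction, but they have two limitations. They concern points that are large relative to the curve, and they say nothing for an intermediate range of ratios of the two heights; see \cite{YYZ} for explicit versions. We remove the first limitation by applying Dyson's lemma at $p$ points at once. This idea is Bombieri's equivariant Thue--Siegel principle \cite{Bom,BPV}, which was devised for approximations to algebraic numbers. We remove the second by showing that the Vojta range begins at a ratio independent of $p$, whereas Liouville's inequality covers ratios up to a fixed multiple of $p$.

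Garcia-Fritz and Pasten \cite{GFP} also use automorphisms, together with Mumford's inequality, to bound heights. For $G=\mu_p$, their hypothesis fails as soon as the rank over a field containing $\zeta_p$ is positive. Amoroso, Masser and Zannier \cite{AMZ} proved a specialization theorem for the Mordell--Lang problem in tori; Example \ref{ExPencil} gives an analogue for a non-isotrivial pencil of Jacobians.

A proof of Vojta's conjecture has very recently been announced \cite{OAI}, and an effective height bound for rational points on plane curves is quoted in \cite{Cub}. We know these results only at second hand and use neither. Height bounds and qualitative uniformity statements do not by themselves give the exact rank bounds above, or statements that are uniform over all number fields.

Section 2 computes the N\'eron--Tate pairing on $C$ up to an error independent of $f$. Section 3 proves near-orthogonality and the three theorems. Section 4 records the resulting algorithm, and Section 5 gives examples.

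\begin{remark}
The method needs a large group $G$, so it does not apply to the genus $3$ curves of \cite{BC}. We have not optimized $p_0$, which is far too large for machine computation.
\end{remark}

\section{Heights on superelliptic curves}

\subsection{Notation and two standard results}
We work over a number field containing $\zeta_p$, the $\alpha_i$, and the points under discussion. The absolute value $|\cdot|_v$ extends a standard one on $\Q$. Sums $\sum_v$ over places carry the usual weights, so that $h(a)=\sum_v\log^+|a|_v$ and the archimedean places have total weight $1$. Put
\[
c=7n\log p,\qquad w(P)=e(P)+c .
\]

Let $r_v(P)=\min_i|x(P)-\alpha_i|_v$, so that $e(P)=-\sum_v\log r_v(P)$. Let $\kappa_v=1/2$ if $v\mid\infty$ and $\kappa_v=|p|_v^{p/(p-1)}$ otherwise. Then $-\sum_v\log\kappa_v\le2\log p$. Put $R_v(P)=\kappa_vr_v(P)$. The binomial series
\begin{equation}\label{binomial}
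y=y(P)\prod_i\Big(1+\frac{x-x(P)}{x(P)-\alpha_i}\Big)^{1/p}
\end{equation}
converges for $|x-x(P)|_v<R_v(P)$. Hence the preimage of this disc in $C$ consists of $p$ disjoint discs $B_v(\sigma P)\ni\sigma P$, indexed by $\sigma\in G$. Define
\[
\lambda_v(P,Q)=\log\frac{R_v(P)}{|x(Q)-x(P)|_v}\quad\text{if }Q\in B_v(P),
\]
and $\lambda_v(P,Q)=0$ otherwise. When $x(P)\ne x(Q)$, put
\[
M_\sigma=M_\sigma(P,Q)=\sum_v\lambda_v(\sigma P,Q),\qquad \overline M=\frac1p\sum_\sigma M_\sigma .
\]
These numbers, like $e(P)$, are unchanged by affine changes of $x$ and by rescaling $y$.

We use two standard results. The first is Siegel's lemma \cite[\S2.9]{BG}. If a nonzero subspace $W\subset K^D$ is cut out by independent linear forms $L_1,\dots,L_t$, then it contains a nonzero vector of height at most
\begin{equation}\label{siegel}
\frac1{\dim W}\sum_i\Big(h(L_i)+\frac12\log D\Big)+O_K(1).
\end{equation}

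The second is N\'eron's formula for the pairing $\la\ ,\ \ra$ with $\la a,a\ra=\hat h_{2\Theta}(a)$; see \cite{Gro}, and \cite{Zha,Thu} for the non-archimedean potential theory. Let $D$ be a divisor of degree zero with complex coefficients. On the complex or Berkovich analytification of $C$ at $v$ there is a function $u_{D,v}$, unique up to a constant, which is harmonic away from $D$ and has singularity $-\operatorname{ord}_z(D)\log|t_z|_v$ at each point $z$. Here $t_z$ is a local parameter chosen independently of $v$. For $E$ of degree zero with real coefficients,
\begin{equation}\label{neron}
\la D,E\ra=-\sum_vu_{D,v}(E),
\end{equation}
where at a point common to $D$ and $E$ the singular term is subtracted before evaluating.

\subsection{Elementary estimates}
We say that the coordinates are \emph{normalized at $P$} if $f$ is monic, $\alpha_1=0$ and $x(P)=1$. In this case $r_v(P)\le1$ for all $v$.

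\begin{lemma}\label{elementary}
Let $P,Q\in C^\circ$ and $W=\max\{w(P),w(Q)\}$. In coordinates normalized at $P$:
\begin{itemize}
\item[(a)] $h(f)\le(n-1)(e(P)+\log2)$;
\item[(b)] $h(x(Q))\le 2W-\log 2$;
\item[(c)] $h(y(Q)/y(P))\le4nW/p$;
\item[(d)] if $x(Q)\ne1$, then $h(x(Q))-w(P)\le\sum_\sigma M_\sigma\le2W$;
\item[(e)] if $y(Q)=y(P)$, then $w(Q)\le n^2w(P)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $x=x(Q)$. By the definition of $e$, we have $h(1-\alpha_i)\le e(P)$ and $h((x-\alpha_i)/x)\le e(Q)$. This gives (a). It also gives $h(\alpha_2/x)\le e(Q)+\log2$, and hence (b). Now each $(x-\alpha_i)/(1-\alpha_i)$ has height at most $4W$, and their product is $(y(Q)/y(P))^p$. This gives (c).

For (d), note that $\sum_\sigma M_\sigma=\sum_v\log^+(R_v(P)/|x-1|_v)$. Since $R_v(P)\le 1$, this lies between $h(x-1)+\sum_v\log R_v(P)$ and $h(x-1)$.

For (e), let $A_v=\max\{1,|\alpha_1|_v,\dots,|\alpha_n|_v\}$. From $f(x)=f(1)$ we get $|x|_v\le3A_v$ if $v\mid\infty$, and $|x|_v\le A_v$ otherwise. Thus $|f(1)|_v\le r_v(Q)(4A_v)^{n-1}$, with the $4$ omitted at finite places. By the product formula, $e(Q)\le(n-1)(h(f)+\log4)$. Now apply (a).
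\end{proof}

\subsection{The N\'eron--Tate pairing}
For a character $\chi\colon G\to\mathbb C^\times$ define
\[
\la a,b\ra_\chi=\sum_{\sigma\in G}\overline{\chi(\sigma)}\,\la\sigma a,b\ra .
\]
This is $p$ times the pairing of the $\chi$-components of $a$ and $b$. It is therefore a positive semidefinite Hermitian form, and $\la\theta a,b\ra_\chi=\chi(\theta)\la a,b\ra_\chi$ for $\theta\in\Q[G]$. It vanishes for $\chi=1$.

\begin{proposition}\label{pairing}
Let $\chi\neq1$, and let $P,Q\in C^\circ$ with $x(P)\ne x(Q)$. Then
\[
\big|\la P,P\ra_\chi-e(P)\big|\le c,\qquad
\Big|\la P,Q\ra_\chi+\sum_\sigma\overline{\chi(\sigma)}M_\sigma\Big|\le c .
\]
\end{proposition}

\begin{proof}
Let $D=\sum_\sigma\overline{\chi(\sigma)}(\sigma P)$, and normalize $u=u_{D,v}$ by $u(\infty)=0$. Then $u(\sigma z)=\overline{\chi(\sigma)}u(z)$. Put
\[
\phi=u-\sum_\sigma\overline{\chi(\sigma)}\lambda_v(\sigma P,\cdot),\qquad b_v=\sup|\phi| .
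\]
The function $\phi$ is continuous, and it is harmonic away from the boundaries of the discs $B_v(\sigma P)$. By \eqref{neron}, it suffices to show that $\sum_vb_v\le c-2\log p$.

\emph{Finite places.} Let $z$ be the boundary point of $B_v(P)$. The Laplacian of $\phi$ is, up to sign, $\sum_\sigma\overline{\chi(\sigma)}\delta_{\sigma z}$. Therefore $b_v=|\phi(z)|$, and the Dirichlet energy of $\phi$ is $pb_v$.

Consider the point of the Berkovich line given by the closed disc of radius $r_v(P)$ about $x(P)$. The reduction of $f$ there is a polynomial of degree between $1$ and $n<p$, so it is not a $p$-th power. Hence this point has a single preimage in $C$. The image of $z$ is joined to it by a path of length $L=-\log\kappa_v$. Lift this path as far as its first point with a single preimage. We get $p$ paths of length at most $L$, with disjoint interiors, which join the points $\sigma z$ to a fixed point of $G$. At that point $\phi$ vanishes. If $L=0$, then $b_v=0$. Otherwise Cauchy--Schwarz on these paths gives $pb_v\ge pb_v^2/L$. In both cases $b_v\le-\log\kappa_v$.

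\emph{Infinite places.} Write $x=x(P)+r_v(P)\,te^{i\vartheta}$. Let $\mathbb E_t$ denote the mean over the preimage in $C$ of the circle with parameter $t$. For all but finitely many $t>1$, this circle avoids the roots and encloses $j$ of them, where $1\le j\le n$. Continuation once around it multiplies $u$ by $\exp(2\pi ijk_v/p)$, where $k_v\in(\Z/p\Z)^\times$ depends only on $\chi$ and on the complex embedding. Let $\delta_v\le1/2$ be the least distance from $jk_v/p$ to $\Z$, for $1\le j\le n$. Fourier expansion gives $\mathbb E_t|\partial_\vartheta u|^2\ge\delta_v^2\,\mathbb E_t|u|^2$. Since $u(\infty)=0$,
\[
\delta_v\mathbb E_1|u|^2\le 2\delta_v\int_1^\infty\mathbb E_t|u\,\partial_tu|\,dt
\le\int_1^\infty\mathbb E_t\big(|t\partial_tu|^2+|\partial_\vartheta u|^2\big)\frac{dt}t .
\]
For $t<1$, on the sheet through $P$, we have $u=-\log t+\sum_{j\in\Z}a_jt^{|j|}e^{ij\vartheta}$. Apply Green's formula on $\{t>s\}$ and let $s\uparrow1$. This shows that the last integral equals $\operatorname{Re}a_0-\sum_j|j||a_j|^2$. Thus
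\[
\delta_v\sum_j|a_j|^2+\sum_j|j||a_j|^2\le|a_0| ,
\]
so $|a_0|\le1/\delta_v$ and $\sum_{j\ne0}|a_j|^2\le1/\delta_v$. On $B_v(P)$, where $t<1/2$, we obtain
\[
|\phi|\le\log2+\frac1{\delta_v}+\sqrt{\frac{2}{3\delta_v}}\le\frac2{\delta_v}.
\]
By the maximum principle, $b_v\le2/\delta_v$.

As the embedding varies, $k_v$ is equidistributed in $(\Z/p\Z)^\times$. Hence
\[
\sum_{v\mid\infty}\frac1{\delta_v}\le\frac{n}{p-1}\sum_{k=1}^{(p-1)/2}\frac{2p}k\le\frac52n\log p .
\]
Altogether $\sum_vb_v\le(5n+2)\log p\le c-2\log p$.
\end{proof}

Let $\gamma(P,Q)=(\la\sigma P,Q\ra)_\sigma\in\mathbb R^G$, and let $\|\cdot\|$ be the Euclidean norm. Parseval's identity and Proposition \ref{pairing} give
\begin{equation}\label{parseval}
\|\gamma(P,Q)\|^2=\frac1p\sum_{\chi\ne1}|\la P,Q\ra_\chi|^2,\qquad
\big\|\gamma(P,Q)+(M_\sigma-\overline M)_\sigma\big\|\le c .
\end{equation}

\section{Explicit estimates}

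The main step is the following.

\begin{theorem}\label{orth}
Let $0<\varepsilon\le1$ and $p\ge2\cdot10^{10}n^{24}\varepsilon^{-10}$. Let $P,Q\in C^\circ$ satisfy $f(P)\ne f(Q)$ and $w(P),w(Q)\ge2c/\varepsilon^2$. Then
\[
\sum_{\sigma\in G}\la\sigma P,Q\ra^2\le\varepsilon^2\,w(P)\,w(Q).
\]
\end{theorem}

\subsection{Dyson's lemma along an orbit}
We need a variant of Vojta's form of Dyson's lemma \cite{Voj89}, and we include the short proof. Fix real numbers $w_1,w_2>0$. Let $z_1,z_2$ be local parameters on the two factors at a point $\xi\in C\times C$. For a germ $\varphi=\sum a_{ij}z_1^iz_2^j$ put
\[
\nu_\xi(\varphi)=\min\{iw_1+jw_2: a_{ij}\neq0\}.
\]
For an effective divisor, define $\nu_\xi$ by a local equation.

\begin{lemma}\label{dyson}
Let $D$ be an effective divisor on $C\times C$, and put $d_1=D\cdot(C\times\mathrm{pt})$ and $d_2=D\cdot(\mathrm{pt}\times C)$. Let $\Xi$ be a set of $p$ points with distinct first coordinates and distinct second coordinates. Then
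\[
\sum_{\xi\in\Xi}\nu_\xi(D)\le w_1d_1+w_2d_2+\sqrt{p\,w_1w_2\,(D^2+np\,d_2^2)} .
\]
\end{lemma}

\begin{proof}
Coprime germs $\varphi,\psi$ have intersection multiplicity at least $\nu_\xi(\varphi)\nu_\xi(\psi)/(w_1w_2)$. For integer weights this follows by substituting $z_i=t_i^{w_i}$, and in general by scaling and continuity.

Let $Z$ be an irreducible curve that is not a fibre of either projection, and let $m=Z\cdot(\mathrm{pt}\times C)$. If $\varphi$ is a local equation of $Z$, the expressions $(\partial\varphi/\partial z_1)\,dz_1$ define a nonzero section of $(\mathcal O(Z)\otimes\mathrm{pr}_1^*\Omega^1_C)|_Z$. Hence
\[
Z^2+(2g-2)m\ge\sum_\xi\frac{\nu_\xi(Z)(\nu_\xi(Z)-w_1)}{w_1w_2}.
\]
Since $\nu_\xi(Z)\le mw_2$ and $2g-2+p\le np$, it follows that $Z^2+npm\ge\sum_\xi\nu_\xi(Z)^2/(w_1w_2)$.

Write $D=D'+\Phi$, where $\Phi$ collects the components that are fibres. Expand $D'^2$, using the last inequality for self-intersections and the first paragraph for distinct components. We find
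\[
D'^2+np\,d_2^2\ge\sum_\xi\frac{\nu_\xi(D')^2}{w_1w_2}.
\]
As $\Phi$ is nef, $D'^2\le D^2$. Each fibre contains at most one point of $\Xi$, so $\sum_\xi\nu_\xi(\Phi)\le w_1d_1+w_2d_2$. The result follows by Cauchy--Schwarz.
\end{proof}

\subsection{Bounding the numbers $M_\sigma$}
We distinguish two cases. In Case I the ratio $w(Q)/w(P)$ is small compared with $p$. In Case II it is large compared with a power of $n$. The two cases overlap when $p$ is large.

\begin{proposition}[Case I]\label{caseI}
If $f(P)\ne f(Q)$ and $w(P)\le w(Q)$, then
\[
\sum_\sigma M_\sigma^2\le2w(Q)\Big(\frac{4n\,w(Q)}p+1\Big).
\]
\end{proposition}

\begin{proof}
Let $\rho=y(Q)/y(\sigma P)$, so that $\rho\ne1$. If $Q\in B_v(\sigma P)$, then \eqref{binomial} gives
\[
|\rho-1|_v\le t:=|x(Q)-x(P)|_v/R_v(P).
\]
At a finite place this holds factor by factor. At an infinite place it follows from $e^{nt/p}-1\le t$. Therefore $M_\sigma\le h(\rho-1)\le4nw(Q)/p+1$, by Lemma \ref{elementary}(c). Now use Lemma \ref{elementary}(d).
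\end{proof}

For $a\in\mathbb R^G$, let $a^+$ and $a^-$ be its positive and negative parts.

\begin{proposition}[Case II]\label{caseII}
Let $0<\delta\le1$ and $p\ge4000\,n^2\delta^{-4}$. Let $P,Q\in C^\circ$ with $x(P)\ne x(Q)$, let $w_1\ge w(P)$, and suppose that $w_2:=w(Q)\ge10^6n^5\delta^{-8}w_1$. Then
\[
\big\|(M_\sigma-\overline M)_\sigma^+\big\|\le\delta\sqrt{w_1w_2}.
\]
\end{proposition}

\begin{proof}
Normalize the coordinates at $P$. It suffices to bound $\sum_\sigma m_\sigma(M_\sigma-\overline M)$ for rational numbers $m_\sigma\ge0$ with $\sum m_\sigma^2\le1$. Put $s=\sum m_\sigma\le\sqrt p$. Let $A\ge n$ and $0<\eta\le1$ be rational parameters.

\emph{Step 1: the divisor.} Let $\Delta_\sigma=\{(z,\sigma z)\}\subset C\times C$. Then $\Delta_\sigma^2=2-2g$, and $\Delta_\sigma\cdot\Delta_\tau=n+1$ for $\sigma\ne\tau$. Consider
\[
V=a(\infty\times C)+b(C\times\infty)-\sum_\sigma m_\sigma\Delta_\sigma,\qquad a=d_1+s,\quad b=d_2+s.
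\]
It has $V\cdot(C\times\mathrm{pt})=d_1$ and $V\cdot(\mathrm{pt}\times C)=d_2$, and
\[
V^2=2d_1d_2-(n-1)\Big(p\sum m_\sigma^2-s^2\Big).
\]
Take $d_1=pA$, and choose $d_2$ so that $V^2=2\eta p$. Then
\begin{equation}\label{sizes}
0<d_2\le n/A,\qquad sb\le2p,\qquad a+b+g\le2pA .
\end{equation}
Let $N\to\infty$ through sufficiently divisible integers, all other data being fixed. Since $d_2>0$, we have $h^2(NV)=0$ for large $N$. By Riemann--Roch, $h^0(NV)\ge\eta pN^2-O(N)$.

\emph{Step 2: a section of small height.} A section of $NV$ is a linear combination $F$ of the monomials
\[
x_1^iy_1^jx_2^{i'}y_2^{j'},\qquad 0\le j,j'<p,\quad pi+nj\le Na,\quad pi'+nj'\le Nb,
\]
which vanishes to order $Nm_\sigma$ along each $\Delta_\sigma$. Filter by the order $t$ of vanishing along $\Delta_\sigma$. The $t$-th quotient embeds in the sections of a line bundle of degree $N(a+b)+t(2g-2)$ on $\Delta_\sigma$. By \eqref{sizes}, the conditions along $\Delta_\sigma$ therefore have rank at most $2pA\,m_\sigma N^2+O(N)$.

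To write these conditions as linear forms, substitute
\[
x_1=x,\quad y_1=y,\quad x_2=x+Uf(x),\quad y_2=\sigma y\prod_l\Big(1+\frac{Uf(x)}{x-\alpha_l}\Big)^{1/p}.
\]
Take the coefficient of $U^t$ for each $t<Nm_\sigma$, and reduce it once by $y^p=f(x)$. Put $H_v=\prod_l\max\{1,|\alpha_l|_v\}$. At a finite place, the result for a single monomial has coefficients of size at most $H_v(H_v/\kappa_v)^t$. At an infinite place, put $L=2^nH_v$. The sum of the absolute values of the coefficients is majorized by $L(1+LU)^{i'}(1-LU)^{-n}$, whose $t$-th coefficient is at most $2^{i'+n}L(2L)^t$. By Lemma \ref{elementary}(a),
\[
h(f)+n\log2+2\log p\le nw_1 .
\]
So each of the linear forms attached to $\Delta_\sigma$ has height at most $N(nw_1m_\sigma+b/p)+O(1)$. Now $\sum_\sigma m_\sigma(nw_1m_\sigma+b/p)\le2nw_1$. Hence \eqref{siegel} gives a nonzero section $F$ whose coefficient vector has height
\begin{equation}\label{heightF}
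h(F)\le\frac{4nAw_1}\eta N+o(N).
\end{equation}

\emph{Step 3: the product formula.} Fix $\tau\in G$ and let $\xi=(\tau P,\tau Q)$. Expand $F$ at $\xi$ in $z_1=x_1-1$ and $z_2=x_2-x(Q)$. Let $\beta z_1^iz_2^j$ be a term with $\beta\ne0$ and $iw_1+jw_2=\nu_\xi(F)$. Put $R'_v=R_v(Q)$ at finite places and $R'_v=r_v(Q)/3$ at infinite places. We claim that
\begin{equation}\label{cauchy}
|\beta|_v\le S_v\,R_v(P)^{-i}\,(R_v')^{-j}\exp\Big(-N\sum_\sigma m_\sigma\lambda_v(\sigma P,Q)\Big).
\end{equation}
Here $S_v$ is the supremum of $|F|_v$ over $|x_1|_v\le2$ and $|x_2|_v\le2\max\{1,|x(Q)|_v\}$, with both factors $2$ omitted at finite places.

If $Q$ lies in none of the discs $B_v(\sigma P)$, then \eqref{cauchy} is Cauchy's inequality; note that $r_v(P)\le1$ and $r_v(Q)\le|x(Q)|_v$. Suppose that $Q\in B_v(\sigma P)$. On the sheets through $\tau P$ and $\sigma\tau P$ we can write $F=(x_2-x_1)^{Nm_\sigma}F_1$ with $F_1$ analytic. By the minimality of $(i,j)$, the number $\beta$ is $(x(Q)-1)^{Nm_\sigma}$ times the corresponding coefficient of $F_1$. Moreover,
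\[
|F_1|_v\le S_vR_v(P)^{-Nm_\sigma}.
\]
At a finite place this holds on $B_v(\tau P)\times B_v(\tau Q)$, because $B_v(\tau Q)=B_v(\sigma\tau P)$ and the Gauss norm is multiplicative. At an infinite place it holds for $|x_1-1|_v\le r_v(P)/2$ and $|x_2-1|_v<r_v(P)$, by the maximum principle in $x_2$. The latter disc contains the disc of radius $R_v'$ about $x(Q)$, since $r_v(Q)\le3r_v(P)/2$. Cauchy's inequality for $F_1$ now gives \eqref{cauchy}.

The polynomial $F$ has $O(N^2)$ terms and degree less than $p$ in $y_1$ and $y_2$. Therefore
\[
\sum_v\log S_v\le h(F)+\frac{Nb}p\,h(x(Q))+2AN+o(N).
\]
By Lemma \ref{elementary}(b) and (d),
\[
\frac bp\,h(x(Q))=\frac{s+d_2}p\,h(x(Q))\le s\overline M+w_1+\frac{2nw_2}{pA}.
\]
Also $-\sum_v\log R_v(P)\le w_1$, $-\sum_v\log R_v'\le w_2$, and $w_1+2A\le Aw_1$. Applying the product formula to $\beta$ and using \eqref{heightF}, we get
\begin{equation}\label{lower}
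\sum_\sigma m_\sigma(M_\sigma-\overline M)\le\Big(\frac{4n}\eta+1\Big)Aw_1+\frac{2nw_2}{pA}+\frac{\nu_\xi(F)}N+o(1).
\end{equation}

\emph{Step 4: Dyson's lemma.} Inequality \eqref{lower} holds at all $p$ points $\xi=(\tau P,\tau Q)$. These have distinct first and distinct second coordinates. They lie on no component of $V$, so $F$ is a local equation there for its divisor as a section of $NV$. By Lemma \ref{dyson}, one of them satisfies
\[
\frac{\nu_\xi(F)}N\le Aw_1+\frac{nw_2}{pA}+\sqrt{w_1w_2\Big(2\eta+\frac{n^3}{A^2}\Big)}.
\]
Letting $N\to\infty$, we conclude that
\[
\sum_\sigma m_\sigma(M_\sigma-\overline M)\le\frac{5nAw_1}\eta+\frac{3nw_2}{pA}+\sqrt{w_1w_2\Big(2\eta+\frac{n^3}{A^2}\Big)}.
\]
By continuity, this also holds for real $A$ and $\eta$. Choose
\[
\eta=\frac{\delta^2}{16},\qquad A=\frac{\delta^3}{320\,n}\sqrt{\frac{w_2}{w_1}} .
\]
Then $A^2\ge8n^3/\delta^2$, and the three terms are at most $\delta/4$, $\delta/4$ and $\delta/2$ times $\sqrt{w_1w_2}$.
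\end{proof}

Proposition \ref{caseII} bounds only the negative entries of $\gamma(P,Q)$. We reach the positive entries through the relation given by a fibre of $y$.

\begin{proof}[Proof of Theorem \ref{orth}]
By symmetry we may assume that $w(P)\le w(Q)$. Put $R=2.56\cdot10^8n^{23}\varepsilon^{-8}$ and $X=\sqrt{w(P)w(Q)}$.

If $w(Q)\le R\,w(P)$, then Proposition \ref{caseI} gives
\[
\sum_\sigma(M_\sigma-\overline M)^2\le\sum_\sigma M_\sigma^2\le\Big(\frac{8nR}p+\frac2{w(P)}\Big)X^2\le\frac{\varepsilon^2X^2}4 .
\]
As $c\le\varepsilon X/2$, the result follows from \eqref{parseval}.

Suppose that $w(Q)>R\,w(P)$. Write the divisor of $y-y(P)$ as $(P_1)+\dots+(P_n)-n(\infty)$, with $P_1=P$. Each $P_l$ lies in $C^\circ$ and has $f(P_l)\ne f(Q)$. By Lemma \ref{elementary}(e), Proposition \ref{caseII} applies to every pair $(P_l,Q)$, with $w_1=n^2w(P)$ and $\delta=\varepsilon/(2n^2)$. With \eqref{parseval}, it gives
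\[
\|\gamma(P_l,Q)^-\|\le\frac{\varepsilon X}{2n}+c .
\]
Since $\sum_l\gamma(P_l,Q)=0$, we have $\gamma(P,Q)^+\le\sum_{l\ge2}\gamma(P_l,Q)^-$ entry by entry. Hence
\[
\|\gamma(P,Q)\|\le\sum_{l=1}^n\|\gamma(P_l,Q)^-\|\le\frac{\varepsilon X}2+nc .
\]
Finally, $nc\le nX/\sqrt R\le\varepsilon X/2$.
\end{proof}

\subsection{Independence}
For points of higher degree we need to allow sums of conjugate points.

\begin{proposition}\label{blocks}
Let $\ell\ge kd^3$ and $p\ge p_0(\ell)$. For $1\le i\le k$, let $E_i$ be a sum of at most $d$ points $P\in C^\circ$, all with $e(P)\ge e_0(\ell)$ and with a common value $w(P)=W_i$. Suppose that points occurring in different $E_i$ have different values of $f$, and that
\begin{equation}\label{long}
\la E_i,E_i\ra_\chi\ge \frac{W_i}{4d}\qquad\text{for all }\chi\ne1 .
\end{equation}
Then $E_1,\dots,E_k$ are linearly independent over $\Q(\zeta_p)$. Condition \eqref{long} holds automatically when $E_i$ is a single point.
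\end{proposition}

\begin{proof}
The last assertion follows from Proposition \ref{pairing}. For $\chi\ne1$, let $I+B_\chi$ be the Gram matrix of the $E_i$ for $\la\ ,\ \ra_\chi$, after scaling each $E_i$ to length one. Apply Theorem \ref{orth} with $\varepsilon=1/(5\ell)$. By \eqref{parseval} and the triangle inequality, for $i\neq j$,
\[
\frac1p\sum_{\chi\ne1}|\la E_i,E_j\ra_\chi|^2\le d^4\varepsilon^2W_iW_j .
\]
So the Hilbert--Schmidt norms satisfy
\[
\frac1p\sum_{\chi\ne1}\|B_\chi\|^2\le16k^2d^6\varepsilon^2\le\frac{16}{25}.
\]
Each $\chi\ne1$ induces an embedding of $\Q(\zeta_p)$ in $\mathbb C$. A nontrivial relation among the $E_i$ would therefore make every $I+B_\chi$ singular. Then $\|B_\chi\|\ge1$ for all $\chi\neq1$, and the left side would be at least $(p-1)/p>16/25$.
\end{proof}

\begin{lemma}\label{conjugates}
Let $f\in K[x]$ and $Q\in C^\circ$. Then
\begin{equation}\label{xbound}
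h(x(Q))\le\frac{e(Q)}{n-1}+h(f)+\frac n2 .
\end{equation}
Suppose also that $K(Q)=K(x(Q))$ has degree at most $d\le n/2$ over $K$, and that $e(Q)\ge13d^2(h(f)+c)$. Then the sum $E$ of the conjugates of $Q$ satisfies $\la E,E\ra_\chi\ge w(Q)/(4d)$ for all $\chi\neq 1$.
\end{lemma}

\begin{proof}
For $a\ne b$ put
\[
\mu_v(a,b)=\log\frac{2\max\{1,|a|_v\}\max\{1,|b|_v\}}{|a-b|_v}\ge0,
\]
omitting the $2$ at finite places. Then $\sum_v\mu_v(a,b)=h(a)+h(b)+\log2$. Write $x=x(Q)$, and let $\alpha_{j(v)}$ be a root nearest to $x$ at $v$. By the product formula,
\[
e(Q)=\sum_v\sum_{i\ne j(v)}\log|x-\alpha_i|_v .
\]
The identities $\alpha_i-\alpha_j=(x-\alpha_j)-(x-\alpha_i)$ and $x(\alpha_i-\alpha_j)=\alpha_i(x-\alpha_j)-\alpha_j(x-\alpha_i)$ give
\[
\log|x-\alpha_i|_v\ge\log^+|x|_v-\mu_v(\alpha_i,\alpha_{j(v)})\qquad(i\neq j(v)).
\]
Hence $e(Q)\ge(n-1)(h(x)-h(f))-\binom n2\log2$, which proves \eqref{xbound}.

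All conjugates of $Q$ have the same value of $e$, and they have distinct $x$-coordinates. Let $Q',Q''$ be two of them. Since $r_v(Q')\le|x(Q')-\alpha_1|_v$,
\[
\sum_\sigma M_\sigma(Q',Q'')\le\sum_v\big(\mu_v(x(Q'),x(Q''))+\log^+|\alpha_1|_v\big)\le 2h(x)+h(f)+\log2 .
\]
By Proposition \ref{pairing} and \eqref{xbound}, we get $|\la Q',Q''\ra_\chi|\le2e(Q)/(n-1)+3h(f)+2c$. Since $1-2(d-1)/(n-1)\ge1/(2d)$, every conjugate $Q'$ satisfies
\[
\operatorname{Re}\la Q',E\ra_\chi\ge\frac{e(Q)}{2d}-3d(h(f)+c)\ge\frac{w(Q)}{4d}.
\]
Summing over $Q'$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmInd}]
This is Proposition \ref{blocks} with $d=1$ and $\ell=k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmQ}]
Let $\ell=r+1$. By Theorem \ref{ThmInd}, $f$ takes at most $r$ values on the rational points of $C^\circ$ with $e\ge e_0(\ell)$. If $P,Q\in C^\circ$ are rational points with $e<e_0(\ell)$, then Lemma \ref{elementary}(c) gives
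\[
h\big(y(Q)/y(P)\big)\le\frac{4n(e_0(\ell)+c)}p<\log2 .
\]
So $y(Q)=\pm y(P)$, and such points contribute at most two further values. Each of these $r+2$ values, and also the value $0$, accounts for at most $n$ rational points. The only other point is $\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmDeg}]
Take $t\le r+1$ distinct Galois orbits in $T$. For each, choose an $f$-primitive point as in the definition of $T$. The conjugates of these points number at most $td$, and they have distinct values of $f$. By Proposition \ref{blocks} they are independent. Their $t$ traces are then independent as well, and they lie in $J(K)$. So $t\le r$, which proves (i).

In (ii) we may take $t=r$, and the traces then span the same space as $J(K)$. Let $Q$ have degree at most $d$, with $f(Q)\notin T$. Since $p>d$ is prime, $f(Q)$ is a $p$-th power in $K(x(Q))$. After replacing $Q$ by some $\sigma Q$, we may therefore assume that $K(Q)=K(x(Q))$.

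Suppose that $e(Q)\ge13d^2h(f)+e_0(\ell)$. Then Lemma \ref{conjugates} applies to the trace $E$ of $Q$. As $T$ is Galois stable, no conjugate of $Q$ has its value of $f$ in $T$. By Proposition \ref{blocks}, with $k\le rd+1$, the class $E\in J(K)$ is independent of the points chosen above. This is a contradiction. So $e(Q)<13d^2h(f)+e_0(\ell)$, and \eqref{xbound} gives (ii).
\end{proof}

\section{The algorithm}

Theorem \ref{ThmDeg}(ii) gives the following procedure. It involves no auxiliary prime and no sieve, and it always terminates.

\begin{algorithm}\quad\\
\textbf{Input:}
\begin{itemize}
\item A curve $C\colon y^p=f(x)$ over a number field $K$, and an integer $d\le n/2$.
\item An upper bound $r$ for the dimension of the $\Q(\zeta_p)$-span of $J(K)$, such that $p\ge p_0(\ell)$ for $\ell=(r+1)d^4$.
\item A list of $r$ points of degree at most $d$, which are $f$-primitive, have $e\ge e_0(\ell)$, and have pairwise non-conjugate values of $f$.
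\end{itemize}
\textbf{Output:} All points of $C$ of degree at most $d$ over $K$.
\begin{itemize}
\item[1.] Let $T$ be the set of conjugates of the values of $f$ at the given points.
\item[2.] List the roots of $f(x)-t$ for $t\in T\cup\{0\}$.
\item[3.] List the finitely many $x$ of degree at most $d$ over $K$ with $h(x)\le14d^2h(f)+2e_0(\ell)$.
\item[4.] Return $\infty$ and the points of degree at most $d$ whose $x$-coordinates were listed.
\end{itemize}
\end{algorithm}

If $d=1$ and \eqref{nosmall} rules out points with $e<e_0(\ell)$, then Step 3 can be omitted, so no search is needed.

\section{Examples}

\begin{example}[The hypotheses]
Neither hypothesis on the points in Theorem \ref{ThmInd} can be dropped. On $y^p=\prod_{i=1}^n(x-a_i)+b^p$, the points $(a_i,b)$ have the same value of $f$ and sum to zero in $J$. On $y^p=x^n+1$, the point $(0,1)$ has $e=0$ and is killed by $n$.
\end{example}

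\begin{example}[Rank one]
Let $f\in\Q[x]$ have degree $n\ge4$, and let $p\ge p_0(32)$. Suppose that the left side of \eqref{nosmall} exceeds $2e_0(32)+2$, that $J(\Q)$ has rank one, and that we know one rational point $P\in C^\circ$. Apply Theorem \ref{ThmDeg} with $r=1$ and $d=2$. Then $T=\{f(P)\}$, so
\[
C(\Q)=\{\infty\}\cup\{(x,0):x\in\Q,\ f(x)=0\}\cup\{(x,y(P)):x\in\Q,\ f(x)=f(P)\}.
\]
No quadratic point of $C^\circ$ is $f$-primitive, so every quadratic point has a rational $y$-coordinate. Each one satisfies $y\in\{0,y(P)\}$ or $h(x)\le56\,h(f)+2e_0(32)$. This determines $W_2(\Q)$ for every such curve.
\end{example}

\begin{example}[A pencil beyond the Chabauty range]\label{ExPencil}
Let $n\ge3$ and $p\ge p_0(n+1)$. Let $L$ be the polynomial of degree less than $n$ with $L(i)=i^p$ for $1\le i\le n$. Its degree is exactly $n-1$, since the divided differences of $x^p$ at these points are positive. Consider
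\[
C_t\colon\ y^p=(x-1)(x-2)\cdots(x-n)+t^pL(x),
\]
with the points $P_i=(i,it)$ for $1\le i\le n$.

At $t=0$ the roots of the right side are distinct, and as $t\to\infty$ exactly one of them tends to infinity. For a suitable numbering of the roots, the ratio in \eqref{nosmall} is therefore a nonconstant algebraic function of $t$, and its height tends to infinity with $h(t)$. So once $t\in\Qb$ has sufficiently large height, every point of $C_t^\circ$ has $e\ge e_0(n+1)$.

For such $t$, let $\Gamma_t$ be the division group of $\sum_i\Z[\zeta_p]P_i$ in the Jacobian of $C_t$. By Theorem \ref{ThmInd}, it has rank $n(p-1)>2g$, and
\[
C_t(\Qb)\cap\Gamma_t\subset\{\infty\}\cup\big\{(x,y): y^p\in\{0,t^p,(2t)^p,\dots,(nt)^p\}\big\}.
\]
No Mordell--Weil rank is assumed here, and the degree of $t$ is unrestricted.
\end{example}

\begin{thebibliography}{KRZB}

\bibitem[AMZ]{AMZ} F. Amoroso, D. Masser and U. Zannier, \emph{Bounded height in pencils of finitely generated subgroups}, Duke Math. J. \textbf{166} (2017).

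\bibitem[BC]{BC} J. S. Balakrishnan and J. Caro, \emph{A refined Chabauty--Coleman bound for surfaces}, arXiv preprint, January 2025.

\bibitem[Bom]{Bom} E. Bombieri, \emph{Effective Diophantine approximation on $\mathbb G_m$}, Ann. Scuola Norm. Sup. Pisa \textbf{20} (1993).

\bibitem[BG]{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge University Press, 2006.

\bibitem[BPV]{BPV} E. Bombieri, A. J. van der Poorten and J. D. Vaaler, \emph{Effective measures of irrationality for cubic extensions of number fields}, Ann. Scuola Norm. Sup. Pisa \textbf{23} (1996).

\bibitem[CP]{CP} J. Caro and H. Pasten, \emph{A Chabauty--Coleman bound for surfaces}, Invent. Math. \textbf{234} (2023).

\bibitem[Col]{Col} R. F. Coleman, \emph{Effective Chabauty}, Duke Math. J. \textbf{52} (1985).

\bibitem[Cub]{Cub} \emph{An explicit conditional height bound for perfect cuboids}, arXiv:2612.17510, Assumption 1.

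\bibitem[GFP]{GFP} N. Garcia-Fritz and H. Pasten, \emph{Effective Mordell for curves with enough automorphisms}, arXiv:2503.10443.

\bibitem[Gro]{Gro} B. H. Gross, \emph{Local heights on curves}, in Arithmetic Geometry, Springer, 1986.

\bibitem[KRZB]{KRZB} E. Katz, J. Rabinoff and D. Zureick-Brown, \emph{Uniform bounds for the number of rational points on curves of small Mordell--Weil rank}, Duke Math. J. \textbf{165} (2016).

\bibitem[Mum]{Mum} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. \textbf{87} (1965).

\bibitem[OAI]{OAI} OpenAI, \emph{Vojta's conjecture and strong Bombieri--Lang}, preprint, December 2026, as cited in arXiv:2612.21341.

\bibitem[Sik]{Sik} S. Siksek, \emph{Chabauty for symmetric powers of curves}, Algebra Number Theory \textbf{3} (2009).

\bibitem[Sto]{Sto} M. Stoll, \emph{Independence of rational points on twists of a given curve}, Compos. Math. \textbf{142} (2006).

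\bibitem[Thu]{Thu} A. Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}, thesis, Rennes, 2005.

\bibitem[Voj89]{Voj89} P. Vojta, \emph{Dyson's lemma for products of two curves of arbitrary genus}, Invent. Math. \textbf{98} (1989).

\bibitem[Voj91]{Voj91} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. \textbf{133} (1991).

\bibitem[YYZ]{YYZ} J. Yu, X. Yuan and S. Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, arXiv:2602.01820.

\bibitem[Zha]{Zha} S. Zhang, \emph{Admissible pairing on a curve}, Invent. Math. \textbf{112} (1993).

\end{thebibliography}
\end{document}
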